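# Conforming Delaunay Triangulations and Voronoi Diagrams via Polynomially Many Guards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ hyperplanes in $\mathbb R^d$, for a fixed $d$, we show how to compute a set $S$ of $n^{O(1)}$ points, such that the Voronoi cell of a point of $S$ meets a hyperplane only if the point lies on it. The bound does not depend on angles, distances or bit lengths. It follows that every simplicial complex in $\mathbb R^d$ has a conforming Delaunay triangulation of polynomial size. In the plane this has been known since 1993. In three dimensions, to our knowledge, no bound in terms of $n$ alone was known.

We also show that every bounded $d$-dimensional polyhedron is exactly a union of cells in the Voronoi diagram of polynomially many sites.

## 1. Introduction

**Inserting points.** A Voronoi diagram is determined by its sites, so the way to impose structure on it is to insert more sites. Bhattiprolu and Har-Peled [BH14] call such sites *guards*. Motivated by meshing, they showed that $O(n^{1-1/d})$ guards split the Voronoi diagram of $n$ points into two balanced parts. They also approximated the number of guards needed to realize a prescribed partition of the points. In meshing, however, the prescribed structure is polyhedral: the edges and faces of a model have to appear in the mesh.

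**Conforming Delaunay triangulations.** A Delaunay triangulation *conforms* to a simplicial complex if every simplex of the complex is a union of faces of the triangulation. The basic question is how many points such a triangulation needs, for a complex with $n$ simplices.

**The planar case.** Edelsbrunner and Tan [ET93] proved that $O(n^3)$ points suffice in the plane, and that $\Omega(n^2)$ are sometimes necessary. Bishop [Bis16] improved the upper bound to $O(n^{2.5})$.

**Higher dimensions.** In $\mathbb R^3$, conforming triangulations were constructed by Murphy *et al.* [MMG01], Cohen-Steiner *et al.* [CCY04], and Cheng and Poon [CP06]. These algorithms protect the vertices and edges with small balls. Their output size depends on the geometry of the input, and is unbounded even for a complex of constant size. Whether polynomially many points suffice is a long-standing question; see [CDS12] for background. A standard way around it is to give up the empty sphere property, and use constrained triangulations [She08].

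**Conforming Voronoi diagrams.** The dual problem asks for sites whose Voronoi cells tile a given polyhedron. It arises in nearest neighbor classification [SDHK95] and in Voronoi meshing [ABE+20]. Here too a polynomial bound is known in the plane [Bis16], while the constructions in space depend on the local feature size.

**Why is this difficult?** Suppose two faces of the input are much closer to each other than the spacing of the points on them. Then a point on one face forces a matching point on the other. These demands propagate around cycles of faces, and need not close up. Refining until the spacing is smaller than the gap solves this, but at an unbounded cost.

### 1.1. Our Results

The dimension $d\ge2$ is fixed throughout. Running times are in the real RAM model with square roots.

**(A) Guards for hyperplanes.** Given $n$ hyperplanes in $\mathbb R^d$, we compute in polynomial time a set of $n^{O(1)}$ guards, such that the closed Voronoi cell of a guard is disjoint from every hyperplane that does not contain the guard. See Theorem 3.11.

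**Sketch of algorithm.** The algorithm builds a tree of depth $d$. A node of level $k$ handles the $k$-dimensional flats passing near its center, and these are nearly parallel. It places one *anchor* on each flat, moving between the flats in the order of Prim's algorithm. A cycle therefore fails to close up only across a gap that is about as wide as any other on the cycle. Around each anchor the node places a net of children, but only at polynomially many distances.

Skipping the other distances makes the size independent of the geometry. It also creates very long Voronoi cells, along which some gaps widen and others do not. To handle this, the construction moves by rotations about suitable flats, and the analysis tracks the ratios of a family of affine functions over a cell.

**(B) Conforming Delaunay triangulations.** For any $n$ simplices in $\mathbb R^d$, we compute $n^{O(1)}$ points such that *every* Delaunay triangulation of these points conforms to the simplices. See Section 4.

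**(C) Conforming Voronoi diagrams.** For any partition of a bounded region into $d$-dimensional polyhedra with $n$ facets overall, we obtain $n^{O(1)}$ sites such that each polyhedron is a union of Voronoi cells. See Section 5.

**Significance of Results.** For $d\geq 3$, these appear to be the first bounds for (B) and (C) that depend only on the combinatorial size of the input. Thus small angles and narrow gaps force at most a polynomial blowup, in any fixed dimension. The exponent is $2^{O(d)}$, and we made no attempt to optimize it. The construction is not practical, and it does not improve the planar bounds.

**How do the results relate to known results?** Guards on spheres appear in [BH14], and in the protecting balls of [MMG01, CCY04]. Matching points across narrow gaps by circular moves, and controlling their propagation, is central to [ET93, Bis16]. The first of these papers also uses a minimum spanning tree, in a different role. Our nets are Whitney decompositions, and our auxiliary flats are in the spirit of Lipschitz stratifications [Mos85, Par94]. The proofs do not rely on any of these results.

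## 2. Preliminaries

The notations $O(\cdot)$, $\lesssim$ and $\gtrsim$ hide positive constants that depend only on $d$. All *functions* are affine functions on $\mathbb R^d$.

For a flat $G$, let $\pi_G$ be the orthogonal projection onto $G$. Let $T_G$ be the linear space parallel to $G$, and let $P_G$ be the orthogonal projection onto $T_G$. Write $x^G=x-\pi_G(x)$. For each flat we fix $d-\dim G$ functions that vanish on it and have orthonormal gradients. These are its *equations*, and $x^G=\sum_\ell \ell(x)\nabla \ell$, where the sum is over the equations of $G$.

**Definition 2.1.** A finite set $S$ *conforms* to the hyperplane $\{\ell=0\}$ if, for every $z\in\mathbb R^d$ and every nearest neighbor $p\in S$ of $z$, we have that $\ell(p)\ne0$ implies $\ell(z)\ell(p)>0$.

**Auxiliary flats.** Let $\mathcal G_{d-1}$ consist of the input hyperplanes and the $d$ coordinate hyperplanes, and let $\mathcal F_{d-1}$ be the set of their equations. For $k=d-1,\ldots,0$, define

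$$
\begin{aligned}
\mathcal G_{k-1}&=\{\,G\cap\{f=0\} \mid G\in\mathcal G_k,\ f\in\mathcal F_k \text{ is not constant on } G\,\},\\
\mathcal F_{k-1}&=\mathcal F_k\ \cup\ \{\,f\circ\pi_G \mid f\in\mathcal F_k,\ G\in\mathcal G_k\,\}\ \cup\ \{\text{equations of the flats of }\mathcal G_{k-1}\}.
\end{aligned}
$$

For $k\ge0$, the set $\mathcal G_k$ is a nonempty set of $k$-flats, while $\mathcal G_{-1}=\emptyset$. Let $\rho_k(x)$ be the distance from $x$ to the nearest flat of $\mathcal G_k$. Then $\infty=\rho_{-1}\ge\rho_0\ge\cdots\ge\rho_{d-1}$.

**Multipliers.** Let $N$ be the set of nonzero values $\|\nabla f\|$, for $f\in\mathcal F_{-1}$. For $0\le k\le d$, let $\Gamma_k$ be the set of products of at most $3^{d-k}$ elements of $N\cup N^{-1}$, and let
$$\mathcal H_k=\Gamma_k\mathcal F_{k-1}=\{\gamma f\mid \gamma\in\Gamma_k,\ f\in\mathcal F_{k-1}\}.$$
Note that $\mathcal H_{k+1}\subseteq\Gamma_k\mathcal F_k\subseteq\mathcal H_k$. Furthermore,

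$$f,g\in\mathcal H_{k+1}\ \text{ and }\ \nabla f\neq0\quad\Longrightarrow\quad g/\|\nabla f\|\in\Gamma_k\mathcal F_k. \tag{2.1}$$

**Parameters.** Let $m=n^{O(1)}$ be an upper bound on the sizes of all the sets $\mathcal G_k$ and $\mathcal H_k$. We also require $m$ to exceed a sufficiently large constant depending on $d$. For $0\le k\le d$, set
$$\eta_k=m^{-100^{d-k}},\qquad U_k=\eta_0^{-100^{d-k}},\qquad s_k(x)=\min_{0\le i<k}\eta_i\rho_i(x),$$
where $s_0=\infty$. Thus $\eta_{k-1}=\eta_k^{100}$ and $U_{k-1}=U_k^{100}$. For $k\ge1$, the map $s_k$ is $\eta_{k-1}$-Lipschitz, and

$$\eta_0\,\rho_{k-1}(x)\le s_k(x)\le\eta_k^{100}\rho_{k-1}(x). \tag{2.2}$$

When a level $k<d$ is understood, we write $\eta=\eta_k$, $U=U_k$ and $\delta=\eta^{50}$. Then $\eta\le m^{-100}$ and $U\ge\eta_0^{-100}\ge\eta^{-100}$.

## 3. Computing the guards

### 3.1. Preliminaries, and how to step between flats

A *node* of level $k$ has a *center* $x$ with $\rho_{k-1}(x)>0$, and a *scale* $s=s_k(x)$. Its *ball* is centered at $x$ and has radius $\eta_k^{-3}s$. At level $0$ the ball is the whole space, and the center plays no role. A flat of $\mathcal G_k$ is *nearby* if it meets the ball.

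**Definition 3.1.** Consider a node of level $k<d$. A nonzero function $F\in\mathcal H_k$ is *steady* if $\|\nabla F\|\,\rho_{k-1}(x)\le d\,|F(x)|$. At level $0$ this means that $F$ is constant. The numbers $|F(x)|$, for steady $F$, are the *critical values* of the node. A number $r>0$ is *live* if $[r/U^4,\,rU^4]$ contains a critical value. It is *isolated* if $[r/U^3,\,rU^3]$ contains none.

**Lemma 3.2.** *Let $G$ be a nearby flat, and let $a\in G$ be a point in the ball.*

*(A) A steady function $F$ has value $(1\pm O(\delta))F(x)$ throughout the ball.*

*(B) If $f\in\Gamma_k\mathcal F_k$, then $f\circ\pi_G$ is zero or steady.*

*(C) For any other flat $G'\in\mathcal G_k$, the distance $\mathrm{dist}(a,G')$ is within a constant factor of a critical value. It changes by a factor of at most $2$ as $a$ moves on $G$ inside the ball. If $G'$ is nearby, then $\|P_G-P_{G'}\|=O(\delta)$.*

*(D) If $k\ge1$, there is a critical value in $[\rho_{k-1}(x)/d,\ \rho_{k-1}(x)]$. Every $r\in[s,\rho_{k-1}(x)]$ is live.*

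*Proof.* For $k=0$, steady functions are constant and flats are points, so the claims are immediate. Assume $k\ge 1$. Part (A) follows from Eq. (2.2).

(B) We have $F=f\circ\pi_G\in\mathcal H_k$. If $F$ is not constant, then $Z=G\cap\{f=0\}$ is in $\mathcal G_{k-1}$. Hence $|F(x)|=\|\nabla F\|\,\mathrm{dist}(\pi_G(x),Z)\ge\|\nabla F\|\,\rho_{k-1}(x)/2$.

(C) Apply (A) and (B) to the equations $\ell$ of $G'$, at least one of which is not identically zero on $G$. This gives the first two claims. If $G'$ is nearby, then $|\ell(\pi_G(x))|\lesssim\eta^{-3}s$, and steadiness gives $\|P_G\nabla\ell\|=\|\nabla(\ell\circ\pi_G)\|=O(\delta)$. The two flats have the same dimension, so the last claim follows.

(D) Take the flat of $\mathcal G_{k-1}$ nearest to $x$. Its equation with the largest absolute value at $x$ is steady, and provides the critical value. Now use Eq. (2.2). ∎

**Reference functions.** For a live $r\le10s/\eta$, fix a steady $F$ with $U^{-4}\le|F(x)|/r\le U^4$, and set $f_r=rF/F(x)$. We have $\|\nabla f_r\|=O(\delta)$, and $f_r=(1\pm O(\delta))r$ in the ball. For a point $a$ in the ball, on a nearby flat $G$, let $h_a=P_G\nabla f_r/f_r(a)$. Then $r\|h_a\|=O(\delta)$, and
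$$1+\langle h_a,\xi-a\rangle=f_r(\pi_G(\xi))/f_r(a)\qquad\text{for all }\xi\in\mathbb R^d.$$

The algorithm makes two kinds of *steps* of *radius* $r$. Each moves a point around the axis $G\cap\{f_r=0\}$, or orthogonally to $G$ if $f_r$ is constant on $G$.

**Outward step.** Given $a\in G$ and a vector $w\perp T_G$ of length $r$, move from $a$ to
$$y=a+\kappa\Bigl(w-\frac{r^2}{2}h_a\Bigr),\qquad\text{where }\kappa=\frac1{1+r^2\|h_a\|^2/4}.$$
Then $\|y-(a+w)\|=O(\delta r)$. Expanding the squares gives

$$\|\xi-y\|^2-\|\xi-a\|^2=\kappa\Bigl(r^2\,\frac{f_r(\pi_G(\xi))}{f_r(a)}-2\langle\xi^G,w\rangle\Bigr). \tag{3.1}$$

**Link.** Given a point $q$ at distance $D\le r$ from $G$, let $b=\pi_G(q)$. Let $\tau\in[0,D^2/2]$ solve $2\tau+\tau^2\|h_b\|^2=D^2$, and move from $q$ to $a=b+\tau h_b\in G$. Then $\|a-b\|=O(\delta D)$, and
$$\|\xi-q\|^2-\|\xi-a\|^2=2\tau\,\frac{f_r(\pi_G(\xi))}{f_r(b)}-2\langle\xi^G,q-b\rangle .$$

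Observe that $f_r(\pi_G(\xi))=f_r(\xi)-\langle\nabla f_r,\xi^G\rangle$. Thus, for a step of either kind, with endpoints $q$ and $q'$, we have

$$\|\xi-q'\|^2-\|\xi-q\|^2=\langle u,\xi^G\rangle+\gamma f_r(\xi),\qquad\text{where } \|u\|,\ |\gamma|=O(r). \tag{3.2}$$

### 3.2. The Algorithm

Start with a root of level $0$. A node of level $d$ outputs its center as a guard. A node of level $k<d$ does the following, where all its children have level $k+1$.

1. If $k\ge1$ and $\rho_k(x)>2s/\eta$, create a single child centered at $x$, and stop.
2. If $k=0$, let the first *anchor* be any point of $\mathcal G_0$. Otherwise, link $x$ to its nearest flat of $\mathcal G_k$, with radius $\max(s,\rho_k(x))$. The endpoint is the anchor of this flat.
3. While some flat of $\mathcal G_k$ without an anchor is within distance $10s/\eta$ of an anchor, take the closest such pair $(a,G)$. Link $a$ to $G$, with radius $\mathrm{dist}(a,G)$. The endpoint is the anchor of $G$.
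4. The *net radii* are the numbers $M(1+\eta)^i\le3s/\eta$, where $M$ is a critical value, $i$ is an integer, and $U^{-4}\le(1+\eta)^i\le U^4$. For every anchor $a$, with flat $G$, fix an $\eta$-dense set of $O(\eta^{-d})$ unit vectors orthogonal to $T_G$. For every such vector $v$ and every net radius $r$, take the outward step from $a$ with $w=rv$. If its endpoint $y$ has $\rho_k(y)\ge r/2$, create a child centered at $y$.
5. Output all the anchors as guards.

The radii of the links are live by Lemma 3.2 (C) and (D). Lemma 3.4 below verifies that all steps stay inside the ball of the node. Let $S$ be the set of all guards.

**Observation 3.3.** Let $a$ be the anchor of $G$.

(A) If $w\perp T_G$, and $\|w\|\le2.5s/\eta$ is live, then one of the outward steps from $a$ has radius $(1\pm\eta)\|w\|$ and ends within distance $O(\eta\|w\|)$ of $a+w$.

(B) If no flat of $\mathcal G_k$ is at a distance in $[r/4,4r]$ from $a$, then every outward step of radius $r$ from $a$ creates a child. Indeed, a flat closer than $r/4$ is nearly parallel to $G$ by Lemma 3.2 (C), so it is at distance at least $r/2$ from the endpoint. This clearly also holds for a flat farther than $4r$.

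**Lemma 3.4.** *Consider a node of level $k\ge1$, with center $x$ and scale $s$.*

*(A) All points constructed in its subtree are within distance $\eta_k^{-2}s$ of $x$. Each guard of the subtree is joined to $x$ by $O(m)$ steps of radius $O(s/\eta_k)$.*

*(B) Some guard of the subtree is within distance $O(s)$ of $x$.*

*Proof.* We use downward induction on $k$, the case $k=d$ being trivial.

(A) A step of radius $r$ has length at most $2r$, and a node makes at most $m$ links. Hence its anchors and children are within distance $30ms/\eta$ of $x$. A child $y$ has $s_{k+1}(y)\le s_k(y)\le2s$. The claim follows by induction, as $30m/\eta+2\eta_{k+1}^{-2}\le\eta^{-2}$.

(B) If the node stops in line 1, use induction. Otherwise, let $r=\rho_k(x)\le2s/\eta$. If $r\le s$, the first anchor is the desired guard. If $r>s$, then $r$ is live. By Observation 3.3 (A), an outward step from the first anchor ends at a point $y$ with $\|y-x\|=O(\eta r)=O(s)$. Since $\rho_k(y)\ge r-O(\eta r)$, the point $y$ is a child, and we apply induction to it. ∎

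**Lemma 3.5.** *Let $a$ and $a'$ be the anchors of two flats $G$ and $G'$ in the same node. Then they are joined by at most $m$ links, each of radius at most $2\,\mathrm{dist}(a,G')$.*

*Proof.* Number the anchors $a_1,a_2,\ldots$ in the order of creation. For $l\geq 2$, let $r_l$ be the radius of the link that created $a_l$. Suppose first that $a=a_i$ and $a'=a_j$ with $i<j$, and let $D=\mathrm{dist}(a,G')$. The pair $(a,G')$ was available in rounds $i+1,\ldots,j$, so $r_{i+1},\ldots,r_j\le D$.

Let $i_0\le i$ be the largest index such that $i_0=1$ or $r_{i_0}>D$. For $i_0<l\le j$ we have $r_l\le D$. The link creating $a_l$ starts at an anchor of index at least $i_0$, since otherwise it would have been preferred in round $i_0$. Thus both $a$ and $a'$ are joined to $a_{i_0}$ by links of radius at most $D$.

If $a'$ was created first, exchange the roles. By Lemma 3.2 (C), we have $\mathrm{dist}(a',G)\le2\,\mathrm{dist}(\pi_{G'}(a),G)\le2\,\mathrm{dist}(a,G')$. ∎

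### 3.3. Correctness

Fix a point $z\in\mathbb R^d$ and a nearest guard $p$ of $z$. Let $\Omega_0,\Omega_1,\ldots$ be the path of nodes from the root to a node that output $p$. The point $z$ may be very far from $p$. Nevertheless, we show that ratios of function values behave at $z$ as they do near $p$.

Let $C$ be a sufficiently large constant, fixed in Lemma 3.10, and chosen before $m$. At level $k\ge1$, define
$$f^\pm=|f(p)|\pm C\,s_k(p)\|\nabla f\|.$$

> **Invariant $I_k$.** For all $f,g\in\mathcal H_k$ with $g^->0$, we have $g(z)g(p)>0$. Furthermore, for all $c\in[U_k^{-20},U_k^{20}]$,
> $$f^+\le c\,g^-\quad\Longrightarrow\quad|f(z)|\le(1+\eta_{k-1})\,c\,|g(z)|.$$

The invariant $I_0$ is the empty statement. For the rest of this subsection, consider a node $\Omega_k$ of the path with $k<d$, center $x$ and scale $s$, and assume $I_k$. For an anchor $a$ of this node, let $G$ be its flat and let $b=\pi_G(z)$. Let $\mathcal K$ be the union of $\Gamma_k\mathcal F_k$ and the set of steady functions.

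#### 3.3.1. Comparing distances

**Lemma 3.6.** *For $f\in\mathcal K$, the values $f(a)$ and $f(b)$ have the same sign, or are both zero. For $f,g\in\mathcal K$ and $c\in[U^{-19},U^{19}]$,*
$$|f(a)|\le c\,|g(a)|\quad\Longrightarrow\quad|f(b)|\le(1+O(\delta))\,c\,|g(b)|.$$

*Proof.* Composing with $\pi_G$ does not change the values at $a$ and $b$. By Lemma 3.2 (B), we may thus assume that $f$ and $g$ are steady. For $k=0$ they are constant, so assume $k\ge1$.

A steady function $F$ has $F(p)=(1\pm O(\delta))F(a)$ and $F^\pm=(1\pm O(\delta))|F(a)|$. By $I_k$, it suffices to prove that $F(b)=(1\pm O(\delta))F(z)$.

We may assume that $F$ is not constant. The function $\hat F=F/\|\nabla F\|$ is in $\mathcal H_k$, and $\hat F^-\gtrsim\rho_{k-1}(x)$. An equation $\ell$ of $G$ is in $\mathcal H_k$, and by Lemma 3.4 (A) it has $\ell^+\lesssim\eta^{-2}s$. Hence $\ell^+\le\delta\hat F^-$, and $I_k$ gives $|\ell(z)|\le2\delta|\hat F(z)|$. Therefore $|F(z)-F(b)|\le\|\nabla F\|\,\|z^G\|\lesssim\delta|F(z)|$. ∎

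We say that $\Lambda>0$ is *$(t,V)$-coherent* if, for all $f\in\mathcal K$ and $c\in[1/V,V]$,

$$
\begin{aligned}
|f(a)|\le ct\ &\Longrightarrow\ |f(b)|\le(1+O(\delta))\,c\Lambda t,\\
|f(a)|\ge ct\ &\Longrightarrow\ |f(b)|\ge(1-O(\delta))\,c\Lambda t.
\end{aligned} \tag{3.3}
$$

Informally, the functions whose size at $a$ is about $t$ are stretched by a factor of $\Lambda$ at $b$. Taking $c=\max(|f(a)|/t,\,1/V)$, and using the sign statement of Lemma 3.6, we get

$$|f(a)|\le Vt\quad\Longrightarrow\quad|f(b)-\Lambda f(a)|\lesssim\Lambda\bigl(\delta|f(a)|+t/V\bigr). \tag{3.4}$$

Let $t\le10s/\eta$ be live. Recall that $f_t$ is a steady function times a factor of absolute value in $[U^{-4},U^4]$. By Lemma 3.6, the number
$$\Lambda_t=f_t(b)/f_t(a)$$
is $(t,U^{14})$-coherent.

The *virtual point* of $\Lambda$ is $\zeta=a+z^G/\Lambda$. Every function $B$ satisfies

$$B(z)-\Lambda B(\zeta)=B(b)-\Lambda B(a). \tag{3.5}$$

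We call this common value the *defect* of $B$. It is linear in $B$. The next lemma says that $p$ is an approximate nearest guard of $\zeta$ as well.

**Lemma 3.7.** *Let $\Lambda$ be $(t,V)$-coherent, with virtual point $\zeta$. Let $p'$ be a guard joined to $p$ by a path of $O(m)$ steps made in the subtree of $\Omega_k$. Assume these steps have radius $O(t)$, and lie within distance $O(mt)$ of $a$. Assume also that either*

*(i) $V=U^{14}$, or*

*(ii) $V=U$, and the only steps of level $k$ on the path are two outward steps from $a$ of the same radius.*

*Then $\|\zeta-p\|\le\|\zeta-p'\|+\eta t$.*

*Proof.* The function $B(\xi)=\|\xi-p'\|^2-\|\xi-p\|^2$ is the sum of the functions in Eq. (3.2), over the steps of the path. We bound their defects.

Consider a step of level $j$, radius $r$ and flat $G'$, where $j>k$, or $j=k$ and we are in case (i). In both cases $U_j^4/V\le U^{-1/2}\le\delta$.

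An equation $\ell$ of $G'$ is in $\mathcal F_j\subseteq\mathcal K$, and $|\ell(a)|\lesssim mt$. By Eq. (3.4), its defect is $O(\Lambda\delta mt)$.

The reference function of the step is $f_r=cF$, where $F\in\mathcal K$ and $U_j^{-4}\le|c|\le U_j^4$. Its value at the step is $O(t)$, and its gradient has norm at most $1$. Hence $|f_r(a)|\lesssim mt$, and $|F(a)|\le Vt$. By Eq. (3.4) applied to $F$, the defect of $f_r$ is $O\bigl(\Lambda(\delta mt+U_j^4t/V)\bigr)=O(\Lambda\delta mt)$. So the step contributes a defect of $O(\Lambda\delta mt^2)$.

In case (ii), by Eq. (3.1), an outward step of radius $r$ from $a$ has defect $\kappa r^2(\Lambda_r-\Lambda)$, whatever its direction. The path traverses one such step towards $a$ and one away from $a$, so the two defects cancel.

Altogether, the defect of $B$ is $O(\Lambda\delta m^2t^2)$, which is at most $\Lambda(\eta t)^2$ in absolute value. Since $p$ is a nearest guard of $z$, we have $B(z)\ge0$. Eq. (3.5) now gives $B(\zeta)\ge-(\eta t)^2$. ∎

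Consider a child $y$ created by an outward step of radius $r$. It has $r/2\le\rho_k(y)\le1.01r$, and thus $s_{k+1}(y)=O(\eta r)$. By Lemma 3.4, its subtree lies within distance $\eta^{1/2}r$ of $y$, uses only steps of radius $O(r)$, and has a guard within distance $O(\eta r)$ of $y$. We use these facts below without further mention.

#### 3.3.2. Locating the virtual point

We first bound how far a Voronoi cell can extend into a skipped range of radii.

**Lemma 3.8.** *Assume that either $p=a$ and $t=0$, or $p$ is in the subtree of a child created from $a$ by an outward step of isolated radius $t$. Then each $f\in\mathcal K$ is either* small, *with $|f(a)|\le2t/U^3$, or* large, *with $|f(a)|>U^3t/2$. Every large $f$ satisfies $|f(b)|\gtrsim U^2\|z^G\|$.*

*Proof.* By Lemma 3.2, the value $|f(a)|$ is zero or within a factor of $2$ of a critical value. This gives the dichotomy. Assume there is a large function, and let $M$ be the smallest critical value exceeding $t$. Then $M>U^3t$.

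There is a net radius $r\in[M/U^2,\,2M/U^2]$. Indeed, for $k\ge1$, Lemma 3.2 (D) gives $M\le\rho_{k-1}(x)$, so that $2M/U^2\le s$ by Eq. (2.2). Note that $r\ge Ut$. There is no critical value strictly between $t$ and $M$. By Lemma 3.2 (C) and Observation 3.3 (B), all outward steps of radius $r$ from $a$ create children.

Let $\zeta$ be the virtual point of $\Lambda_r$, and suppose that $\|\zeta-a\|\ge r$. Let $q$ be the point of the segment $a\zeta$ at distance $r$ from $a$. One of the above children has a guard $p'$ within distance $O(\eta r)$ of $q$. Then
$$\|\zeta-p'\|\le\|\zeta-a\|-r+O(\eta r),\qquad\text{while}\qquad\|\zeta-p\|\ge\|\zeta-a\|-2t.$$
This contradicts Lemma 3.7 (i), applied at scale $r$ to the path from $p$ to $p'$ through $a$.

Hence $\|z^G\|<\Lambda_rr$. A large $f$ has $|f(a)|\ge M/2\ge U^2r/4$, so Eq. (3.3) gives $|f(b)|\gtrsim U^2\Lambda_rr$. ∎

**Lemma 3.9.** *Assume that $p$ is in the subtree of a child $y$ of $\Omega_k$, and that $\eta\rho_k(p)<s_k(p)$. Then $y$ was created by an outward step, of some radius $t\le3\rho_k(p)$, from some anchor $a$. Furthermore, there is a $(t,U)$-coherent $\Lambda$ whose virtual point $\zeta$ satisfies $\|\zeta-p\|\le C_0\,\eta\rho_k(p)$. The constant $C_0$ depends only on $d$, and not on $C$.*

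*Proof.* By Lemma 3.4, we have $\|p-y\|\le\eta^{1/2}\rho_k(y)$, and $s_k(p)\le1.001s$. Thus $\rho_k(y)\le1.01s/\eta$, and the node did not stop in line 1. So $y$ was created by an outward step of a radius $t\le2\rho_k(y)$. In particular, $t\le2.1s/\eta$ and $t\le 3\rho_k(p)$. It remains to find $\Lambda$ with $\|\zeta-p\|=O(\eta t)$.

**Case 1: $t$ is not isolated.** Take $\Lambda=\Lambda_t$. Both $\zeta$ and the point $\bar p=a+p^G$ lie on the flat $a+T_G^\perp$, and $\bar p$ is the projection of $p$ onto this flat. Let $q$ be the point of the segment $\bar p\zeta$ at distance $\min(\|\zeta-\bar p\|,\,t/100)$ from $\bar p$. Then $\|q-y\|\le t/50$, so $0.48t\le\rho_k(q)\le1.03t$. In particular, $\rho_k(q)$ is live.

Let $G'\in\mathcal G_k$ be the flat nearest to $q$. Since $\mathrm{dist}(a,G')\le2.1t\le10s/\eta$, it has an anchor $a'$. By Lemma 3.5, the anchors $a$ and $a'$ are joined by at most $m$ links of radius $O(t)$, where there are no links if $G'=G$. By Lemma 3.2 (C), each of these links, and also the vector $q-a$, has a component of length $O(\delta t)$ in $T_{G'}$. Therefore
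$$\|q-(a'+q^{G'})\|=O(\delta mt).$$
By Observation 3.3 (A), an outward step from $a'$, of radius $(1\pm\eta)\rho_k(q)$, ends within distance $O(\eta t)$ of $q$. It creates a child, as $\rho_k$ is $1$-Lipschitz. This child has a guard $p'$ with $\|p'-q\|=O(\eta t)$.

Apply Lemma 3.7 (i) to the path from $p$ to $p'$ through $y$, $a$ and $a'$. We get
$$\|\zeta-\bar p\|\le\|\zeta-p\|\le\|\zeta-q\|+O(\eta t).$$
This rules out $\|q-\bar p\|=t/100$. Hence $q=\zeta$, and $\|\zeta-p\|=O(\eta t)$.

**Case 2: $t$ is isolated.** Let $\zeta_1$ be the virtual point of $\Lambda_t$. The anchor $a$ is a guard, so Lemma 3.7 (i) gives $\|\zeta_1-p\|\le\|\zeta_1-a\|+\eta t$. Since $\|p-a\|\ge0.9t$, it follows that $\|\zeta_1-a\|\ge t/3$. Set
$$\Lambda=\|z^G\|/t\ \ge\ \Lambda_t/3.$$

We claim that $\Lambda$ is $(t,U)$-coherent. Consider $c\in[1/U,U]$, and use Lemma 3.8. If $|f(a)|\le ct$, then $f$ is small, and the coherence of $\Lambda_t$ gives $|f(b)|\lesssim\Lambda_tt/U^3\lesssim\Lambda t/U^3$. If $|f(a)|\ge ct$, then $f$ is large, and $|f(b)|\gtrsim U^2\Lambda t$. Both bounds are stronger than Eq. (3.3).

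The virtual point $\zeta$ of $\Lambda$ is at distance exactly $t$ from $a$. By Lemma 3.2 (C) and Observation 3.3 (B), all outward steps of radius $t$ from $a$ create children. One of them has a guard $p'$ within distance $O(\eta t)$ of $\zeta$. If this child is $y$ itself, we traverse its outward step twice, once in each direction. Lemma 3.7 (ii) now gives $\|\zeta-p\|=O(\eta t)$. ∎

#### 3.3.3. Maintaining the invariant

**Lemma 3.10.** *Assume $C\ge C_0+3$. If $p$ is in the subtree of a child of $\Omega_k$, then $I_k$ implies $I_{k+1}$.*

*Proof.* Let $s'=s_{k+1}(p)$. If $s'=s_k(p)$, then $I_{k+1}$ is weaker than $I_k$. Otherwise $s'=\eta\rho_k(p)<s_k(p)$, and we take $a$, $t$, $\Lambda$ and $\zeta$ from Lemma 3.9. Then
$$s'\ge\eta t/3,\qquad\|\zeta-p\|\le C_0s',\qquad\|p-a\|,\ \|\zeta-a\|\le2t.$$

Below, $f^\pm$ refers to level $k+1$. Let $K=U^{1/10}$ and $\varepsilon=\eta^{10}$, so that $\delta,\,1/K\le\varepsilon$. The zero function is trivial. Call a nonzero $f\in\mathcal H_{k+1}$ *near* if $|f(a)|\le Kt\|\nabla f\|$, and *far* otherwise.

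**Near functions.** These are not constant. By Eq. (2.1), we can apply Eq. (3.4) to $f/\|\nabla f\|$. Together with Eq. (3.5), this gives
$$\bigl|f(z)/\Lambda-f(p)\bigr|\le(C_0+1)\,s'\|\nabla f\|+O(\delta)\,|f(p)|.$$
Hence

$$|f(z)|\le(1+O(\varepsilon))\,\Lambda f^+. \tag{3.6}$$

If $f^->0$, then also $f(z)f(p)>0$, and

$$|f(z)|\ge(1-O(\varepsilon))\,\Lambda f^0,\qquad\text{where } f^0=f^-+s'\|\nabla f\|. \tag{3.7}$$

The number $f^+$ lies between $\eta t\|\nabla f\|/3$ and $2Kt\|\nabla f\|$. So does $f^0$, when $f^->0$.

**Far functions.** Here $|f(b)|\gtrsim K\Lambda t\|\nabla f\|$. This is trivial if $f$ is constant, and follows from Eq. (3.3) for $f/\|\nabla f\|$ otherwise. Since $\|z-b\|=\Lambda\|\zeta-a\|\le2\Lambda t$, we get

$$f(z)=(1\pm O(\varepsilon))f(b),\qquad f(p)=(1\pm O(\varepsilon))f(a),\qquad f^\pm=(1\pm O(\varepsilon))|f(a)|. \tag{3.8}$$

By Lemma 3.6, we have $f(z)f(p)>0$. This proves the sign statement of $I_{k+1}$.

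Now assume that $g^->0$ and $f^+\le cg^-$, where $c\in[U_{k+1}^{-20},U_{k+1}^{20}]=[U^{-1/5},U^{1/5}]$. We show that $|f(z)|\le(1+O(\varepsilon))\,c\,|g(z)|$. This suffices, as $O(\varepsilon)\le\eta_k$.

- *Both are near.* Use Eqs. (3.6) and (3.7).
- *Both are far.* Use Eq. (3.8) and Lemma 3.6.
- *$f$ is near and $g$ is far.* By Eq. (3.8), we have $|g(a)|\ge(1-O(\varepsilon))f^+/c$. The function $g/\|\nabla f\|$ is in $\mathcal K$ by Eq. (2.1), and $f^+/(c\,t\|\nabla f\|)$ lies in $[U^{-1/2},U^{1/2}]$. So Eq. (3.3) gives $|g(b)|\ge(1-O(\varepsilon))\Lambda f^+/c$. Now use Eqs. (3.6) and (3.8).
- *$f$ is far and $g$ is near.* We have $|f(a)|\le(1+O(\varepsilon))\,c\,g^0$. As in the previous case, Eq. (3.3) applies to $f/\|\nabla g\|$, and gives $|f(b)|\le(1+O(\varepsilon))\,c\Lambda g^0$. Now use Eqs. (3.7) and (3.8). ∎

### 3.4. The result

**Theorem 3.11.** *Given $n$ hyperplanes in $\mathbb R^d$, one can compute, in $n^{O(1)}$ time, a set $S$ of $n^{O(1)}$ points that conforms to all of them. The exponent depends only on $d$.*

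*Proof.* A node has at most $m$ anchors and at most $m$ critical values. Hence it has $O(m^2\eta^{-d-1}\log U)=m^{O(1)}$ children. The tree has depth $d$, which gives the bounds on the size and the running time.

Let $z$ and $p$ be as above, and let $\ell$ be the equation of an input hyperplane with $\ell(p)\ne0$. By Lemma 3.10, the invariant holds at every node on the path to $p$.

Suppose that $p$ is the center of a node of level $d$. Then $s_d(p)\le\eta_{d-1}\rho_{d-1}(p)\le\eta_{d-1}|\ell(p)|$. So $\ell^->0$, and $I_d$ gives $\ell(z)\ell(p)>0$.

Otherwise, $p$ is an anchor $a$ of a node of level $k<d$, and $\ell\in\mathcal K$. Lemma 3.8, with $t=0$, gives $|\ell(b)|\gtrsim U^2\|z-b\|$. By Lemma 3.6, the value $\ell(b)$ is nonzero and has the sign of $\ell(p)$. Hence so does $\ell(z)$. ∎

## 4. Conforming Delaunay triangulations

A *Delaunay triangulation* of $S$ is any triangulation of $\mathrm{conv}(S)$, with vertices in $S$, in which the vertices of each simplex lie on a sphere having no point of $S$ inside it.

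**Theorem 4.1.** *Given $n$ simplices in $\mathbb R^d$, of arbitrary dimensions and possibly intersecting, one can compute in $n^{O(1)}$ time a set $S$ of $n^{O(1)}$ points with the following properties.*

*(i) In every Delaunay triangulation of $S$, each input simplex is a union of faces.*

*(ii) If such a face is contained in an input simplex of the same dimension, then its smallest circumscribed sphere has no point of $S$ inside it.*

*Proof.* Each input simplex is an intersection of at most $d+1$ hyperplanes and closed halfspaces. Apply Theorem 3.11 to all the hyperplanes involved. By Definition 2.1, if $z$ lies on some of these hyperplanes, then all its nearest guards lie on them too. In particular, every input vertex is a guard, so $\mathrm{conv}(S)$ contains the input simplices.

(i) Let $\tau$ be a face of a Delaunay triangulation, and let $z$ be the center of its empty sphere. All vertices of $\tau$ are nearest guards of $z$. If two of them were strictly on opposite sides of a hyperplane $\{\ell=0\}$, we would get both $\ell(z)>0$ and $\ell(z)<0$. Hence the relative interior of $\tau$ lies in a single relatively open face of the arrangement. Each input simplex is a closed union of such faces, and the claim follows.

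(ii) Let $G$ be the affine hull of the input simplex, and let $z\in G$ be the center of the smallest circumscribed sphere of $\tau$. On $G$, this sphere coincides with the empty sphere of $\tau$. So no guard on $G$ is inside it. Since the nearest guards of $z$ lie on $G$, no guard at all is inside it. ∎

## 5. Conforming Voronoi diagrams

Here we want the hyperplanes to be covered by the boundaries of the Voronoi cells. The idea is to split each guard lying on a hyperplane into a tiny cluster of sites. The shape of a cluster comes from the same problem on a sphere.

### 5.1. Preliminaries

**Lemma 5.1.** *Given $n$ hyperplanes through the origin of $\mathbb R^d$, where $d\ge 2$, there is a set $S$ of $n^{O(1)}$ unit vectors such that, for every unit vector $z$ on one of the hyperplanes, all nearest neighbors of $z$ in $S$ lie on this hyperplane.*

*Proof.* Run the algorithm of Section 3.2 without the root. Instead, create a node of level $1$ at each point of an $\eta_0$-dense subset of the unit sphere, of size $O(\eta_0^{-d})$. All flats are linear subspaces, and all functions of $\mathcal F_{-1}$ are linear. The right side of Eq. (3.2) thus vanishes at $\xi=0$, so steps preserve the norm. Hence all guards are unit vectors, and $s_1=\eta_0$ on them.

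Let $p$ be a nearest guard of a unit vector $z$. By Lemma 3.4 (B), we have $\|z-p\|=O(\eta_0)$. For $C$ large enough, it follows that $|f(z)-f(p)|\le Cs_1(p)\|\nabla f\|$ for every function $f$. This implies $I_1$. The analysis at levels $k\ge1$ compares $p$ only to guards in the subtree of $\Omega_1$, so it applies unchanged. ∎

**Lemma 5.2.** *Given $n$ hyperplanes through the origin of $\mathbb R^e$, where $1\le e\le d$, there is a set $W$ of at least two and at most $n^{O(1)}$ unit vectors with the following property. For every $z$ on one of the hyperplanes, the maximum of $\langle z,w\rangle$ over $w\in W$ is attained at least twice.*

*Proof.* We use induction on $e$. For $e=1$, take $W=\{-1,1\}$. For $e\ge2$, start with the set $S$ of Lemma 5.1.

Let $p\in S$ lie on at least one of the hyperplanes, and let $G$ be the intersection of those containing it. They induce hyperplanes in $T_G^\perp$, whose dimension is less than $e$ because $p\in G$. Let $W_p\subseteq T_G^\perp$ be the set provided for them by induction. Replace $p$ by the cluster
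$$\{\sqrt{1-\varepsilon^2}\,p+\varepsilon w\mid w\in W_p\}.$$
The other points of $S$ are kept. The resulting set $W$ has polynomial size, as the recursion has depth at most $d$.

Fix a hyperplane $H$ and a point $p\in S\setminus H$. The quantity $\|z-p\|-\mathrm{dist}(z,S)$ is positive for all unit vectors $z\in H$, so by compactness it is bounded away from zero. Thus, for small $\varepsilon>0$, a nearest point of $W$ to a unit vector $z\in H$ belongs to the cluster of some $p\in H$. In this cluster, the inner product with $z$ is a constant plus $\varepsilon\langle z^G,w\rangle$. Since $G\subseteq H$, we have $z^G\in H\cap T_G^\perp$. So the maximum is attained at least twice. The claim for general $z\in H$ follows by scaling. ∎

### 5.2. The result

**Theorem 5.3.** *Given $n$ hyperplanes and a closed ball in $\mathbb R^d$, there is a set $T$ of $n^{O(1)}$ points, such that every point of the ball lying on one of the hyperplanes has at least two nearest neighbors in $T$. The bound does not depend on the ball.*

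*In particular, for any $n$ hyperplanes, there is a set of $n^{O(1)}$ sites such that every bounded closed $d$-dimensional cell of their arrangement is a union of Voronoi cells.*

*Proof.* Start with the set $S$ of Theorem 3.11. For a guard $p$ lying on some of the hyperplanes, let $G$ be their intersection. Let $W_p\subseteq T_G^\perp$ be the set of Lemma 5.2 for these hyperplanes. Replace $p$ by $p+\varepsilon W_p$, and let $T$ be the resulting set.

Let $z$ be a point of the ball on a hyperplane $H$. By compactness, as above, if $\varepsilon$ is small enough then a nearest site of $z$ belongs to the cluster of a guard $p\in H$. We have
$$\|z-p-\varepsilon w\|^2=\|z-p\|^2+\varepsilon^2-2\varepsilon\langle z^G,w\rangle,$$
and $z^G$ is parallel to $H$. Hence the minimum is attained at least twice.

For the second claim, choose a ball containing all the bounded cells in its interior. Let $A$ be such a cell, and let $V$ be a Voronoi cell whose interior meets $A$. A point in the interior of $V$ has a unique nearest site, so it is not on the boundary of $A$. As the interior of $V$ is connected, we have $V\subseteq A$. These Voronoi cells cover $A$. ∎

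Applying the theorem to the hyperplanes spanned by the facets of a polyhedral partition gives result (C).

## 6. Conclusions

We showed that polynomially many guards make a Delaunay triangulation, or a Voronoi diagram, conform to any polyhedral input in any fixed dimension. The main tool is a placement of guards that skips arbitrarily long ranges of scales, while keeping the guards matched across narrow gaps.

The exponent we obtain is large, and the right exponent in three dimensions remains open. Even in the plane, there is a gap between $n^2$ and $n^{2.5}$. Our construction uses square roots, and it would be useful to have one with rational coordinates of small bit length. Finally, in the plane, conforming Delaunay triangulations are closely tied to nonobtuse triangulations [Bis16]. We do not know whether our approach yields nonobtuse triangulations of polynomial size in higher dimensions.
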